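\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{microtype}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\MdR}{M_{\mathrm{dR}}}
\newcommand{\oS}{\overline\Sigma}
\newcommand{\oX}{\overline X}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\RH}{RH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title[An Ax--Lindemann theorem for the holonomy map]{An Ax--Lindemann theorem for the holonomy of projective structures and rank two connections}
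\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a general compact Riemann surface of genus at least three, every algebraic curve of complex projective structures has Zariski dense holonomy in the $\SL_2(\C)$ character variety. The same holds for every algebraic curve of flat $\SL_2(\C)$ connections that does not come from rank one. This is an Ax--Lindemann theorem for the Riemann--Hilbert correspondence in rank two, and it determines the bi-algebraic subvarieties on such a surface. The proof shows that the asymptotic relations along a curve are preserved by Stokes derivations attached to saddle connections, at zeros of any order. The structure of $\GL_2^+(\R)$ orbit closures supplies enough of these derivations in every direction at infinity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

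The complex projective structures on a compact Riemann surface form an affine space, and their holonomy characters lie in an affine variety, but the map between the two is transcendental. Its position relative to algebraic subvarieties has been studied through its behavior at infinity, a subject proposed by Gallo--Kapovich--Marden \cite[Section~12.4]{GKM00}. Limiting actions on real trees led to the Zariski density of the whole holonomy variety \cite{DK09} and to the finiteness of the fibers of skinning maps \cite{Dum15,Dum17}. Cao--Tan showed that these actions are never abelian, and that a limiting quadratic differential with a multiple zero does not determine them \cite{CT26}.

A tree records only exponential growth rates, and along a single curve of projective structures these rates can satisfy many linear relations. The boundary therefore leaves open a basic transcendence question: which polynomial relations hold among the holonomy traces of an algebraic family? We show that on a general surface the only ones are those valid for all representations.

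\subsection{Main results}

Throughout, $X$ is a compact connected Riemann surface of genus $g\ge2$, with fundamental group $\Gamma$ and space of holomorphic quadratic differentials $Q(X)$. Let $\MdR(X)$ be the moduli space of holomorphic $\SL_2(\C)$ connections on $X$. Let $\X(\Gamma)$ be the character variety, which is irreducible of dimension $6g-6$. Monodromy defines the Riemann--Hilbert map
\[
\RH:\MdR(X)\longrightarrow\X(\Gamma),
\]
an analytic isomorphism between algebraic varieties \cite{Sim94}. Once a reference projective structure and a theta characteristic are chosen, $Q(X)$ is an algebraic subvariety of $\MdR(X)$, and $\RH$ restricts to the holonomy map $\Hol_X$ of projective structures.

\begin{definition}
A connection is \emph{primitive} if its monodromy is irreducible on every subgroup of index at most two in $\Gamma$.
\end{definition}

The other points of $\MdR(X)$ come from connections of rank one, on $X$ or on an unramified double cover. Write $\mathcal M_g$ for the moduli space of curves.

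\begin{theorem}\label{thm:main}
For every $g\ge3$ there is a nonempty Zariski open set $\mathcal U_g\subset\mathcal M_g$ with the following property. Let $X\in\mathcal U_g$, and let $W\subset\MdR(X)$ be an irreducible algebraic subvariety of positive dimension that contains a primitive connection. Then the graph of $\RH|_W$ is Zariski dense in $W\times\X(\Gamma)$. In particular, $\RH(W)$ is Zariski dense in $\X(\Gamma)$.
\end{theorem}

The set $\mathcal U_g$ does not depend on $W$, and $W$ may have any degree and any behavior at infinity. Projective structures have nonelementary holonomy \cite{GKM00}, so they are primitive.

\begin{corollary}\label{cor:projective}
If $X\in\mathcal U_g$, then every algebraic curve in $Q(X)$ has Zariski dense holonomy. For all $\varphi,q\in Q(X)$ with $q\ne0$, the entire functions $z\mapsto\tr\Hol_X(\varphi+zq)(\gamma)$, $\gamma\in\Gamma$, generate a field of transcendence degree $6g-6$ over $\C(z)$.
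\end{corollary}

An algebraic subvariety of $\MdR(X)$ is \emph{bi-algebraic} if its image under $\RH$ is algebraic. Simpson classified such subvarieties in rank one \cite{Sim93}, so the next consequence completes their classification for $\SL_2(\C)$ on these surfaces.

\begin{corollary}\label{cor:bialgebraic}
If $X\in\mathcal U_g$, then an irreducible bi-algebraic subvariety containing a primitive connection is a point or all of $\MdR(X)$.
\end{corollary}

Some surfaces must be excluded. If $X$ is a nontrivial unramified cover of another surface, the connections pulled back from it form a proper bi-algebraic subvariety. We deduce Theorem~\ref{thm:main} from a criterion that holds on every surface and concerns one branch of a curve at infinity.

\begin{definition}\label{def:arc}
Let $\Delta$ be a disk with coordinate $s$. An \emph{arc at infinity} consists of a holomorphic rank two bundle $E$ on $X\times\Delta$ with trivial determinant, an integer $N\ge1$, and tracefree holomorphic connections $\nabla_s$ on $E|_{X\times\{s\}}$ for $s\ne0$. In local holomorphic frames of $E$ we require
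\[
\nabla_s=d-tA(s),\qquad t=s^{-N},
\]
where $A$ is holomorphic across $s=0$ and $q=-\det A(0)\in Q(X)$ is nonzero. We call $q$ the \emph{leading differential}.
\end{definition}

For $q\ne0$, let $\Sigma\to X$ be the smooth double cover on which $q$ is the square of a one-form $\lambda$. It consists of two copies of $X$ if $q$ is already a square. Let $\sigma$ be its involution and $Z\subset\Sigma$ the preimage of the zeros. A superscript $-$ denotes the anti-invariant part under $\sigma$. The two lifts of a saddle connection, oriented so that $\lambda$ has the same integral over both, add up to a class in $H_1(\Sigma,Z;\Q)^-$, defined up to sign.

\begin{definition}\label{def:well-connected}
A saddle connection of $q$ is \emph{isolated} if it is strictly shorter than every other saddle connection parallel to it. The differential $q$ is \emph{well connected} if the following conditions hold.
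\begin{enumerate}
\item The classes of isolated saddle connections span $H_1(\Sigma,Z;\Q)^-$.
\item There are at least two zeros, and any two are joined by a chain of isolated saddle connections.
\item Some three isolated saddle connections bound a flat triangle.
\end{enumerate}
\end{definition}

Let $\Bbbk$ be the field of germs of meromorphic functions at $s=0$.

\begin{theorem}\label{thm:criterion}
Suppose that an arc at infinity contains a primitive connection and that its leading differential is well connected. If $\rho_s$ is the monodromy of $\nabla_s$, then the functions $\tr\rho_s(\gamma)$, $\gamma\in\Gamma$, generate a field of transcendence degree $6g-6$ over $\Bbbk$.
\end{theorem}

\begin{theorem}\label{thm:flat}
Let $g\ge3$. For every $X$, the differentials that are not well connected lie in a proper algebraic subset of $Q(X)$. For $X$ in a nonempty Zariski open set $\mathcal U_g\subset\mathcal M_g$, every nonzero element of $Q(X)$ is well connected.
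\end{theorem}

We do not determine the exceptional surfaces. Our proof of Theorem~\ref{thm:flat} does not cover genus two, where the hyperelliptic involution pairs off too many saddle connections.

\subsection{Related work}

Dumas--Kent proved that $\Hol_X(Q(X))$ is Zariski dense for every $X$ \cite{DK09}. Corollary~\ref{cor:projective} replaces $Q(X)$ by an arbitrary algebraic curve in it. In rank one, Simpson's bi-algebraicity theorem was reproved by Oswal \cite{Osw22} and extended by Pila--Tsimerman to Ax--Lindemann and Ax--Schanuel theorems \cite{PT26}. There both moduli spaces are commutative algebraic groups. In higher rank, Simpson studied the asymptotics of monodromy along lines of connections \cite{Sim91}. We are not aware of an earlier Ax--Lindemann theorem in rank greater than one.

A curve may approach a differential with multiple zeros, so we must allow the degenerations found by Cao--Tan, in which the recessive solutions of nonadjacent sectors become proportional \cite[Section~4]{CT26}. Lemma~\ref{lem:all-multipliers} shows that under the hypotheses of Theorem~\ref{thm:criterion}, no Stokes multiplier is exponentially small along the whole arc. Its starting point, Proposition~\ref{prop:primitive}, borrows from their exclusion theorem the use of a line that is invariant up to errors smaller than any exponential \cite[Section~3]{CT26}.

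Our coordinates are versions, of finite precision, of Voros symbols \cite{Vor83}, Sibuya's Stokes multipliers \cite{Sib75}, and the cross-ratio coordinates used in \cite{GMN13}. For simple zeros, their jump across a saddle connection is the formula of Delabaere--Dillinger--Pham \cite{DDP93}; see also \cite{GMN13,IN14}. Proposition~\ref{prop:watson} is a form of Watson's lemma for cochains, in the spirit of \cite{MR92}. The principle that Stokes jumps preserve algebraic relations underlies \'Ecalle's alien derivations \cite{Eca81} and Ramis's density theorem \cite[Chapter~8]{vdPS03}. We prove what we need directly, without Borel summation.

Theorem~\ref{thm:flat} rests on the theorems of Eskin--Mirzakhani--Mohammadi \cite{EMM15} and Filip \cite{Fil16}, and on the classification of components of strata \cite{KZ03,Lan08,CM14}. The tangent space argument in Lemma~\ref{lem:dominant} is close to one of Wright \cite{Wri20}. The use of one-cylinder surfaces to find saddle connections of multiplicity one comes from \cite{KZ03,Lan08}.

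Section~\ref{sec:estimates} contains the transport estimates. In Section~\ref{sec:symbols} we construct the symbols and the ideal of their asymptotic relations. Section~\ref{sec:independence} proves Theorem~\ref{thm:criterion}, and Section~\ref{sec:flat} proves Theorems~\ref{thm:flat} and~\ref{thm:main}.

\section{Families of connections at infinity}\label{sec:estimates}

\subsection{Algebraic curves and arcs}

\begin{lemma}\label{lem:arc}
Let $C\subset\MdR(X)$ be a closed irreducible algebraic curve. There is an arc at infinity such that $s\mapsto[\nabla_s]$ is a nonconstant map to $C$, under which rational functions on $C$ pull back to elements of $\Bbbk$.
\end{lemma}

\begin{proof}
The curve is not complete, because $\X(\Gamma)$ is affine. Let $M_{\mathrm{Hod}}\to\C$ be the moduli space of semistable $\hbar$-connections. Its fiber at $\hbar=1$ is $\MdR(X)$, and its fiber at $\hbar=0$ parametrizes Higgs bundles. After the nilpotent Higgs bundles are removed, its quotient by $\C^*$ is a compactification of $\MdR(X)$ \cite[Section~11]{Sim97}. Thus a branch of $C$ at infinity lifts, after a ramified base change, to a germ of a curve in $M_{\mathrm{Hod}}$ through a Higgs bundle with nonzero determinant. The space $M_{\mathrm{Hod}}$ is a good quotient of a scheme carrying a universal family, so after another base change the germ comes from a family of $\hbar$-connections. Choose $s$ with $\hbar=s^N$, and divide the $\hbar$-connections by $\hbar$.
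\end{proof}

For a curve $\varphi(s)$ in $Q(X)$, the balanced jet coordinates of \cite[Lemma~2.8]{CT26} give the arc explicitly, with $\varphi/t^2\to-2q$.

\subsection{Ascending paths}

Until the end of Section~\ref{sec:independence}, fix an arc at infinity with leading differential $q$. We regard $t$ as a point of the Riemann surface of the logarithm. For functions on a ray of that surface, $F\preceq G$ means $|F|\le e^{o(|t|)}|G|$ as $|t|\to\infty$, and $F\asymp G$ means $F\preceq G\preceq F$.

Choose a point $x_0\in X$ with $q(x_0)\ne0$, and let $x_0^\pm$ be its preimages in $\Sigma$. By avoiding a set of measure zero, we arrange two properties:
\begin{itemize}
\item[(B1)] No straight segment from $x_0$ to a zero is parallel to a saddle connection.
\item[(B2)] The integral of $\lambda$ along a path from $Z$ to $x_0^+$ is not a rational combination of its periods on $H_1(\Sigma,Z;\Z)$.
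\end{itemize}
Choose a line $\ell_s\subset E_{(x_0,s)}$, holomorphic in $s$, such that $\ell_0$ is not an eigenline of $A(0)$.

Fix a Hermitian metric on $E$ compatible with the trivialization of its determinant. We identify fibers along paths by parallel transport. If flat sections $y,y'$ span the lines $w,w'$, their chordal distance at $x$ is
\begin{equation}\label{eq:chordal}
d_x(w,w')=\frac{|y\wedge y'|}{|y|_x\,|y'|_x}.
\end{equation}
The numerator is independent of $x$.

\begin{definition}
A piecewise linear path in $\Sigma$ is \emph{ascending} if $\re(t\lambda)$ is positive on its tangent vectors and it avoids $Z$, except possibly at its initial point. It is \emph{descending} if its image under $\sigma$ is ascending. A \emph{tail} is an ascending or descending path ending over $x_0$. Its \emph{line} is obtained by transporting $\ell_s$ back along it.
\end{definition}

Every ascending path extends to a strictly longer tail. Indeed, in almost every ascending direction, the ray from its endpoint avoids $Z$ and is dense in its component of $\Sigma$. It therefore passes just below a preimage of $x_0$. We write $[x,x+v]$ for a straight segment over which $\lambda$ has integral $v$. A tail that \emph{extends} a segment is always understood to be strictly longer.

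\begin{lemma}\label{lem:wkb}
The following estimates hold as $|t|\to\infty$.
\begin{enumerate}
\item Transport along a path of length $l$, for a fixed smooth metric on $X$, has norm at most $e^{C|t|l}$.
\item Let $w$ be the line of an ascending tail, spanned by $y$, and let $x\notin Z$ be a point of the tail before its end. Near $x$, the line $w$ converges to the eigenline of $A(0)$ with eigenvalue $-\lambda$, and
\[
d\log|y|=-\re(t\lambda)+o(|t|).
\]
The convergence is locally uniform in the point and in $\arg t$.
\item If $w^+$ and $w^-$ are the lines of an ascending and a descending tail from $x$, then $d_x(w^+,w^-)$ is bounded below when $x\notin Z$.
\item If $w,w'$ are the lines of two ascending tails extending the same segment $[x,x+v]$, then $d_x(w,w')\preceq e^{-2tv}$. Here $x$ may belong to $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Gronwall's inequality gives (1). In a frame of eigenvectors of $A(0)$, flat sections satisfy $dy=t(\diag(\lambda,-\lambda)+o(1))y$. The slope $r=y_1/y_2$ therefore satisfies
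\[
dr=2t\lambda r+o(|t|)(1+|r|^2).
\]
It is bounded at the end of the tail, because $\ell_0$ is not an eigenline. Integrate backward. For any fixed $0<\epsilon<M$ and large $t$, the function $\log|r|$ decreases at a rate at least $c|t|$ while $\epsilon\le|r|\le M$. Hence $r\to0$ away from the end. The same argument applies to nearby paths, which proves (2) and (3). Assertion (4) follows from (2) and \eqref{eq:chordal} when $x\notin Z$. When $x\in Z$, apply it at points of the segment arbitrarily close to $x$ and use (1).
\end{proof}

We also use the Phragm\'en--Lindel\"of theorem in the following form \cite[Lecture~8]{Lev96}. Suppose that $F$ is holomorphic for large $|t|$ in an open sector and satisfies $\log|F|\le C|t|$. Then its \emph{indicator}
\[
h_F(t)=\limsup_{R\to\infty}R^{-1}\log|F(Rt)|
\]
is either identically $-\infty$ or finite, continuous, and locally convex in $t$. The resulting upper bounds for $F$ are uniform on closed subsectors.

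\section{Voros symbols and their relations}\label{sec:symbols}

\subsection{Abelian transport}

For distinct points $w^+,w^-$ of a projective line, let $L(w^+,w^-)$ be the space of multiples of the rational function $(w-w^+)/(w-w^-)$. We identify two such spaces with the same $w^+$ by matching differentials at $w^+$. We identify two with the same $w^-$ by matching principal parts at $w^-$. Multiplication of functions is a duality between $L(w^+,w^-)$ and $L(w^-,w^+)$, compatible with these identifications.

There are two ways to pass from $L(w^+,w^-)$ to $L(z^+,z^-)$. A direct calculation shows that the route through $L(w^+,z^-)$ equals the route through $L(z^+,w^-)$ multiplied by
\begin{equation}\label{eq:square}
\left(1-\frac{(w^+-z^+)(w^--z^-)}{(w^+-w^-)(z^+-z^-)}\right)^2.
\end{equation}

\begin{definition}
A vector $v\in\C^*$ is \emph{free} if no saddle connection, and no segment from $x_0$ to a zero, has period in $[-v,v]$. A pair $(t,v)$ is \emph{admissible} if $v$ is free and $\re(tv)>0$.
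\end{definition}

The free vectors form an open set that contains a punctured disk and is stable under shrinking. Hence the set of admissible pairs is open and connected. Only the ray of $t$ matters in this notion. We normalize $\arg v\in\R$ by $|\arg t+\arg v|<\pi/2$.

Let $\Sigma_v$ be the set of $x$ for which the segment $[x-v/2,x+v/2]$ avoids $Z$. For free $v$, its complement consists of disjoint stars centered at the points of $Z$. Thus the inclusion $\Sigma_v\subset\Sigma\setminus Z$ is a homotopy equivalence.

A \emph{frame} at $x\in\Sigma_v$ is a pair $(w^+,w^-)$, where $w^+$ is the line of an ascending tail extending $[x,x+v/2]$ and $w^-$ is the line of a descending tail extending $[x,x-v/2]$. Since tails can be deformed, a frame remains a frame when $x$, $v$ and $\arg t$ vary slightly. We identify the spaces $L$ of two frames at the same point by either of the routes above. By \eqref{eq:square} and Lemma~\ref{lem:wkb}, these identifications satisfy the cocycle condition with relative error $\preceq e^{-2tv}$.

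Subdividing a path $c$ in $\Sigma_v$ and choosing a frame on each piece defines the \emph{abelian transport} along $c$. A homotopy can be cut into finitely many pieces, each carrying a single frame. Up to a relative error $\preceq e^{-2tv}$, the transport therefore depends only on the homotopy class of $c$ and the frames at its ends.

For $F\in L(w^+,w^-)$, let $\|F\|_x$ be the norm of $dF$ at $w^+$ for the metric $d_x$. As a function of $x$, it is proportional to $|y|_x^2$, where $y$ spans $w^+$. By Lemma~\ref{lem:wkb}, abelian transport along $c$ multiplies norms by a factor
\begin{equation}\label{eq:size}
\asymp\exp\Bigl(-2t\int_c\lambda\Bigr).
\end{equation}

\subsection{Stokes multipliers}

At a zero $p$ of order $m$, there are $m+2$ separatrices parallel to $v$. We call them \emph{prongs} and number them counterclockwise modulo $m+2$. Let $\oX$ and $\oS$ be the real blowups at the zeros and at $Z$. A prong $a$ is a point of $\partial\oX$, with a unique ascending lift $a^\uparrow\in\partial\oS$. Let $a^\circ\in\partial\oS$ be the point at flat angle $\pi/2$ counterclockwise from $a^\uparrow$.

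As $\arg v$ varies, the prongs rotate. We drag paths ending on the boundary along with them, by an isotopy supported in a thin collar. Labels of prongs and homotopy classes of such paths then have a meaning for all admissible pairs.

For each prong $a$, choose the line $w_a$ of an ascending tail that extends the segment of period $v$ along $a^\uparrow$. Near $a^\circ$, the pair $(w_a,w_{a+1})$ is a frame. Parts (1) and (3) of Lemma~\ref{lem:wkb}, applied at points tending to $p$, give
\begin{equation}\label{eq:adjacent}
d_p(w_a,w_{a+1})\asymp1.
\end{equation}
The \emph{Stokes multiplier} of $a$ is the element
\[
F_a(w)=\frac{(w-w_a)(w_{a-1}-w_{a+1})}{(w-w_{a+1})(w_{a-1}-w_a)}
\]
of $L(w_a,w_{a+1})$. It satisfies
\begin{equation}\label{eq:multiplier}
dF_a\big|_{w_a}=d\log\frac{w-w_{a+1}}{w-w_{a-1}}\bigg|_{w_a},\qquad
\|F_a\|_p\asymp d_p(w_{a-1},w_{a+1}).
\end{equation}
At a multiple zero it may be very small or vanish. By Lemma~\ref{lem:wkb}(4) and \eqref{eq:adjacent}, other choices of the lines change $F_a$ by an element of norm $\preceq e^{-2tv}$ at $p$.

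At $x_0^+$ choose a frame whose tails extend the full segments of periods $\pm v$, and use the reversed frame at $x_0^-$. Evaluation at $\ell_s$ trivializes the corresponding spaces $L$. These trivializations are comparable to the norms and are independent of the choice up to a relative error $\preceq e^{-2tv}$. The transport along a path $\gamma$ with ends in $\{x_0^\pm\}$ is now a number $V_\gamma$. The transport of $F_a$ along a path $c$ from $a^\circ$ to $\{x_0^\pm\}$ is a number $S_c$.

Choose paths $\gamma_i$ forming a basis of $H_1(\oS,\{x_0^\pm\};\Z)$, and one path $c_a$ as above for each prong. We introduce the ring of \emph{symbols}
\[
\mathcal R=\Bbbk[V_{\gamma_i}^{\pm1},S_a],
\]
whose indeterminates stand for $V_{\gamma_i}$ and $S_{c_a}$. Every other $V_\gamma$ or $S_c$ is represented by the monomial determined by its homology class. We grade $\mathcal R$ by $\C$. The symbol of a path $c$ has \emph{weight} $-2\int_c\lambda$, and $\Bbbk$ has weight zero.

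Making the choices above for each generator gives a \emph{realization} $P\mapsto P^v$ of symbols as functions of $t$. The preceding estimates prove the following lemma.

\begin{lemma}\label{lem:realization}
Let $(t,v)$ be admissible and let $P$ be homogeneous of weight $\omega$.
\begin{enumerate}
\item A realization $P^v$ is holomorphic and of exponential type for large $|t|$ in a sector about the ray. It is also a realization for all nearby admissible pairs.
\item We have $P^v\preceq e^{t\omega}$, and two realizations differ by $\preceq e^{t\omega-2tv}$.
\item The realizations of the generators are conjugation-invariant rational functions of the pair $(\rho_s,\ell_s)$.
\end{enumerate}
\end{lemma}

A path from $a^\circ$ to $\sigma(b^\circ)$ also defines a monomial, realized by transporting $F_a$ and pairing it with $F_b$. Let $u_a$ be the monomial of the boundary arc of angle $\pi$ from $a^\circ$ to $\sigma((a+1)^\circ)$. This path goes around the tip of one arm of a star, and its frames can all be chosen with second entry $w_{a+1}$. Hence $u_a$ is realized by the cross-ratio $-F_a(w_{a+2})$.

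Suppose that $p$ is a double zero and $\gamma$ is a loop around one of its preimages. The four frames met along $\gamma$ form a square as in \eqref{eq:square}. For these choices,
\begin{equation}\label{eq:weber}
V_\gamma^v=(1+u_a^v)^{\pm2}.
\end{equation}

\subsection{The ideal of relations}

For $P$ homogeneous of weight $\omega$, put
\[
\iota_P(t,v)=\max\bigl\{h_{P^v}(t)-\re(t\omega),\,-2\re(tv)\bigr\}.
\]
By Lemma~\ref{lem:realization}, this is a well-defined, continuous, nonpositive function of the admissible pair. Where it exceeds $-2\re(tv)$, it is locally independent of $v$ and locally convex in $t$. A nonpositive convex function that vanishes at an interior point vanishes nearby. The zero set of $\iota_P$ is therefore open and closed. Consequently, $\iota_P$ is either identically zero or everywhere negative.

\begin{definition}
The \emph{ideal of relations} $I\subset\mathcal R$ is spanned by the homogeneous symbols $P$ with $\iota_P<0$.
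\end{definition}

This is a proper homogeneous ideal. The next proposition says that a relation holds to the full precision of every realization. It is where we use that the family is defined on an entire punctured disk.

\begin{proposition}\label{prop:watson}
If $P\in I$ is homogeneous of weight $\omega$, then $P^v\preceq e^{t\omega-2tv}$ for every admissible pair $(t,v)$.
\end{proposition}

\begin{proof}
Let $\iota$ be the maximum of $\iota_P$ over all homogeneous $P\in I$. Since $\mathcal R$ is Noetherian, it is the maximum over finitely many generators. It is thus continuous and negative, and it has the local properties of $\iota_P$ stated above.

We claim that $\iota$ is periodic in $\arg t$. After a sufficiently divisible number of full turns, $s$, $v$ and all the points $a^\circ$ return to their initial positions. Each path $c_a$ has then acquired some loops around a boundary circle. This change is a graded automorphism of $\mathcal R$. It preserves $I$, because membership in $I$ can be tested at any one admissible pair. The claim follows.

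Given an admissible pair $(t_0,v_0)$, choose $n\ne0$ with $\re(t_0n)=0$. If $n$ is small, the ellipse $\{v_0\cos\alpha+n\sin\alpha\}$ consists of free vectors. Let $v(t)$ be the point of this ellipse that maximizes $\re(tv)$, and put $\|t\|=\re(tv(t))$. This is a Euclidean norm, and $v(t_0)=v_0$. The function
\[
-\iota(t,v(t))/(2\|t\|)
\]
depends only on $\arg t$, is continuous and periodic, and takes values in $(0,1]$. Let $\kappa>0$ be its minimum.

Suppose that $\kappa<1$. Near a minimum point, $\iota(t,v(t))$ is convex in $t$. The convex function $\iota(t,v(t))+2\kappa\|t\|$ has a local maximum there, so it is locally constant. This would make $\|t\|$ concave on an open set, which is false. Therefore $\kappa=1$ and $\iota(t_0,v_0)=-2\re(t_0v_0)$.
\end{proof}

\begin{proposition}\label{prop:primitive}
Suppose that some $\nabla_s$ is primitive. Then there is a prime ideal $\mathfrak p$, minimal over $I$, such that each component of $\oS$ contains a point $a^\uparrow$ with $S_a\notin\mathfrak p$.
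\end{proposition}

\begin{proof}
Let $\Sigma_1$ and $\Sigma_2=\sigma\Sigma_1$ be the components of $\Sigma$, which may coincide. Suppose that the assertion fails. Whenever $a^\uparrow$ lies on $\Sigma_1$ and $b^\uparrow$ on $\Sigma_2$, a power of $S_aS_b$ belongs to $I$. By the definition of $I$, so does $S_aS_b$.

Fix a ray of $t$ and an ascending direction in which all vectors $v$ are free. Let $\delta_i$ be the maximum of $d_p(w_{a-1},w_{a+1})$ over all prongs with $a^\uparrow$ on $\Sigma_i$. Proposition~\ref{prop:watson}, together with \eqref{eq:size} and \eqref{eq:multiplier}, gives $\delta_1\delta_2\preceq e^{-2tv}$. By symmetry, it is enough to treat the values of $t$ with $\delta_1\le\delta_2$. For these, $\delta_1\preceq e^{-tv}$.

At a zero of odd order, steps of two lead from a prong to its neighbor, so this bound would contradict \eqref{eq:adjacent}. Hence $\Sigma\to X$ is unramified, and $\Gamma_1=\pi_1(\Sigma_1)=\pi_1(\Sigma_2)$ has index at most two in $\Gamma$.

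We assign a line to each point $x\in\Sigma_1$.
\begin{itemize}
\item If $[x,x-v]$ avoids $Z$, take the line of a descending tail extending it.
\item If $x\notin Z$ lies on a prong $a^\uparrow$ within distance $|v|$ of its origin, take $w_{a+1}$.
\item If $x\in Z$, take $w_b$ for any prong $b$ descending from $x$.
\end{itemize}
In the second case, $w_{a+1}$ and $w_{a-1}$ are permissible choices for the nearby points on the two sides of the prong. Their distance at $x$ is $\preceq\delta_1$, by Lemma~\ref{lem:wkb}(2) and \eqref{eq:chordal}. In the third case, the lines $w_b$ are within $O(\delta_1)$ of one another, and each nearby point admits one of them as a choice. Parts (1) and (4) of Lemma~\ref{lem:wkb} now show that every $x$ has a neighborhood in which any two assigned lines are at distance $\preceq e^{-tv+|t|}$.

Cover a fixed loop representing $\gamma\in\Gamma_1$ by finitely many such neighborhoods, and transport all the errors to its base point. For the line $w$ assigned to that point, we obtain
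\[
d(\rho_s(\gamma)w,w)\preceq e^{-tv+C_\gamma|t|},
\]
with $C_\gamma$ independent of $v$. In a unitary basis adapted to $w$, the matrices of $\Gamma_1$ are thus triangular up to errors of this form. It follows that $\tr\rho_s(\gamma)-2$ satisfies a bound of the same form for $\gamma\in[\Gamma_1,\Gamma_1]$.

Since $|v|$ is arbitrary, the indicator of $\tr\rho_s(\gamma)-2$ is $-\infty$ on one ray, and hence on all rays. This function is holomorphic on the punctured disk and vanishes to infinite order at $s=0$, so it is zero. Therefore $\rho_s|_{\Gamma_1}$ is reducible for every $s$ \cite[Lemma~1.2.1]{CS83}, contrary to the hypothesis.
\end{proof}

\section{Algebraic independence}\label{sec:independence}

\subsection{Crossing an isolated saddle connection}

Whenever $v$ is parallel to a saddle connection, that connection is an arc in $\oX$ joining two prongs. Drag it back to a fixed reference value of $\arg v$. If the connection is isolated, we call the resulting arc an \emph{edge}. Each isolated connection gives a sequence of edges, which differ by sliding both ends through the same multiple of $\pi$.

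The two ends of an edge are never adjacent prongs. Otherwise the connection would bound a cylinder by itself. The other boundary of that cylinder would contain a parallel connection that is no longer, and it is a different one because $X$ is not a torus.

Let $e$ be an edge with ends $a,a'$. Write $\hat e$ for the sum of its lifts starting at $a^\uparrow$ and $a'^\uparrow$. Let $n_e(c)$ be the algebraic number of times that a path $c$ crosses $\hat e$ from left to right. Sliding both ends of the first lift through $\pi/2$ gives a path from $a^\circ$ to $\sigma(a'^\circ)$, whose monomial we denote by $H_e$.

Define a $\Bbbk$-linear derivation $D_e$ of $\mathcal R$ by
\begin{equation}\label{eq:derivation}
D_eV_\gamma=-2n_e(\gamma)H_eV_\gamma,\qquad
D_eS_b=-2n_e(c_b)H_eS_b+R_{a,b}+R_{a',b}.
\end{equation}
Here $R_{a,b}=0$ except in the cases
\[
R_{a,a}=H_eS_a,\qquad R_{a,a\pm1}=\pm S_{c^\pm}.
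\]
The path $c^\pm$ goes from $a'^\circ$ to $a'^\uparrow$, follows the lift of $e$, turns along the boundary through the angle $\pm\pi+\pi/2$ to reach $(a\pm1)^\circ$, and continues along $c_{a\pm1}$. Thus $R_{a,a\pm1}$ is a unit times $S_{a'}$. The terms $R_{a',b}$ are defined by exchanging $a$ and $a'$.

\begin{proposition}\label{prop:jump}
For every edge $e$, we have $D_eI\subset I$.
\end{proposition}

\begin{proof}
Return to the direction in which the edge is the saddle connection itself. Let $\zeta$ be the period of its lift from $a^\uparrow$, and work on the ray $t\zeta>0$. Put $v_0=(1+\delta)\zeta$, where $0<\delta<1$ is so small that all other parallel connections are longer than $|v_0|$. By (B1), the vectors $v_\pm=e^{\pm i\epsilon}v_0$ are free for small $\epsilon>0$. We construct realizations $P^\pm$ for them that share all choices away from $e$.

Choose the frames over $x_0$, and the lines $w_b$ with $b\ne a,a'$, for the vector $v_0$. Represent each generating path by pieces in $\Sigma_{v_0}$ and short transversals through the midpoints of the lifts of $e$. Choose frames for $v_0$ along the pieces. These choices remain valid for $v_\pm$ when $\epsilon$ is small.

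The separatrix leaving $a$ in the direction $v_+$ passes just to the left of the other end of $e$, and continues beside the prong $a'-1$. For $v_-$, it continues beside $a'+1$. After identifying fibers along $e$, we may therefore take
\[
w_a^\pm=w_{a'\mp1},\qquad w_{a'}^\pm=w_{a\mp1}.
\]
Choose a coordinate $w$ on the projective line in which
\[
w_{a'+1}=0,\qquad w_{a+1}=\infty,\qquad w_{a'-1}=\beta,\qquad w_{a-1}=1/\alpha.
\]
Then $F_a^-=\alpha w$ and $F_{a'}^-=\beta/w$. For $v_-$, the pair $(0,\infty)$ is a frame along the whole lift of $e$ from $a^\uparrow$. Hence $H=\alpha\beta$ realizes $H_e$, and $H\preceq e^{-2t\zeta}$.

Consider a transversal crossing this lift from left to right. At its ends we use the frames $(\beta,\infty)$ and $(0,1/\alpha)$. To stay in $\Sigma_{v_\pm}$, it must be deformed around the tips of the two arms that lie along $e$. Between them it passes through the frame $(\beta,1/\alpha)$ for $v_+$, and through $(0,\infty)$ for $v_-$. Going around a tip leaves one entry of the frame fixed. By \eqref{eq:square}, the transport for $v_+$ is therefore $(1-H)^2$ times the transport for $v_-$. The same calculation applies to the other lift.

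The change in $w_a$ affects three multipliers. Compare their differentials at $w_{a+1}$ and $w_{a-1}$ by means of \eqref{eq:multiplier}, and compare $F_a^\pm$ in $L(\beta,\infty)$. This gives
\[
F_{a+1}^+-F_{a+1}^-=F_{a'}^-,\qquad
F_{a-1}^+-F_{a-1}^-=-\frac{F_{a'}^-}{1-H},\qquad
F_a^+=\frac{F_a^-}{1-H}.
\]
In the first two formulas, $F_{a'}^-$ is transported along the initial part of $c^\pm$. The change in $w_{a'}$ has the symmetric effect. If a prong is adjacent to both $a$ and $a'$, the two contributions add, again by \eqref{eq:multiplier}.

The terms of first order in these formulas are those of \eqref{eq:derivation}. The remaining terms are smaller than the weight by a factor $\preceq e^{-4t\zeta}$. For every homogeneous $P$ of weight $\omega$, it follows that
\[
P^+-P^--(D_eP)^-\preceq e^{t\omega-2tv_-}.
\]
If $P\in I$, then $P^+$ and $P^-$ satisfy this bound by Proposition~\ref{prop:watson}, and so does $(D_eP)^-$. The weight of $D_eP$ is $\omega-2\zeta$, and $\re(tv_-)>t\zeta$. Thus $D_eP\in I$.
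\end{proof}

\subsection{Walks along edges}

From now on in this section, $q$ is well connected. Let $G$ be the abstract graph whose vertices are the zeros and whose arcs are the isolated connections. Let $\widehat G$ be its lift to $\Sigma$, with vertex set $Z$. A \emph{walk} is a concatenation of edges in $\oX$. An edge lifts to an arc from an ascending to a descending prong. Hence a closed walk lifts to a loop precisely when its length is even.

\begin{lemma}\label{lem:walks}
The following statements hold.
\begin{enumerate}
\item Any two prongs are joined by a walk.
\item The part of $\widehat G$ in each component of $\Sigma$ is connected. If $\Sigma$ is connected, there is a closed walk of odd length.
\item The cycles $\sum_j(-1)^j\hat e_j$, for closed walks $e_1,\dots,e_{2k}$ of even length, span $H_1(\oS;\Q)^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a flat triangle with isolated sides, listed counterclockwise. Let $\theta_j$ be its angle at the initial vertex of the $j$th side. Slide the ends of the first side through an angle $\theta$ that makes it an edge. Slide those of the second and third through $\theta+\theta_2$ and $\theta+\theta_2+\theta_3$. The three edges concatenate. Since $\theta_1+\theta_2+\theta_3=\pi$, the resulting walk joins two adjacent prongs and is homotopic to the boundary arc between them.

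Varying $\theta$ by multiples of $\pi$ gives all such arcs at this zero. Two consecutive edges coming from one isolated connection transfer the property from one of its ends to the other. Since $G$ is connected, every boundary arc between adjacent prongs is homotopic to a walk. So is every path between prongs made of boundary arcs and isolated connections. This proves (1).

If $\Sigma$ is disconnected, (2) follows from the connectedness of $G$. Suppose that $\Sigma$ is connected and $\widehat G$ is not. Then $\sigma$ exchanges its two components. The function on $Z$ equal to $\pm1$ on these components has a nonzero coboundary in $H^1(\Sigma,Z;\Q)^-$, which vanishes on all isolated connections. This contradicts Definition~\ref{def:well-connected}(1). Thus $\widehat G$ is connected, and a path from $a^\uparrow$ to $\sigma a^\uparrow$ gives an odd closed walk.

For (3), let $\eta\in H^1(\oS;\Q)^-$ vanish on the stated cycles. It vanishes on the boundary circles, so it belongs to $H^1(\Sigma;\Q)^-$, and it vanishes on the cycles of $\widehat G$. Lift it to $H^1(\Sigma,Z;\Q)^-$. The restriction of the lift to $\widehat G$ is the coboundary of an anti-invariant function on $Z$. Subtracting this coboundary gives a lift that vanishes on all isolated connections. Therefore $\eta=0$.
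\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

Let $\mathfrak p$ be the prime of Proposition~\ref{prop:primitive}, and let $\F$ be the fraction field of $\mathcal R/\mathfrak p$. In characteristic zero, a derivation preserving an ideal preserves its minimal primes \cite{Sei67}. Hence every $D_e$ acts on $\F$.

\begin{lemma}\label{lem:all-multipliers}
Every $S_a$ is nonzero in $\F$.
\end{lemma}

\begin{proof}
Call a point $z\in Z$ \emph{active} if $S_a\ne0$ for some prong ascending from $z$. Each component of $\Sigma$ contains an active point.

Suppose that an edge has ends $a,a'$ at different zeros and that $S_{a'}\ne0$. If $S_{a+1}$ were zero, then $D_eS_{a+1}$ would also be zero. By \eqref{eq:derivation}, however, it would equal a unit times $S_{a'}$. Thus $S_{a+1}\ne0$, and likewise $S_{a-1}\ne0$. These two prongs ascend from the terminal point of the lift starting at $a'^\uparrow$.

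Repeat this argument for the edges with ends $a+j,a'+j$. We find that if a lift of an isolated connection between different zeros has an active end, then all prongs ascending from either end have nonzero multipliers. Every zero lies on such a connection. It therefore suffices to show that all points are active.

By Lemma~\ref{lem:walks}(2), the only remaining possibility is a closed isolated connection whose lift joins an active point $z$ to an inactive point $\sigma z$. The order $m$ of the zero is then even. Choose a corresponding edge $e$ with both ends $a,a'$ ascending from $z$. Then $H_e\ne0$ and $S_{a\pm1}=0$.

If $m>2$, one of the prongs $a\pm1$ is not adjacent to $a'$, and the preceding argument gives a contradiction. If $m=2$, then $u_a=0$, so \eqref{eq:weber} gives $V_\gamma=1$ for a loop $\gamma$ around $z$. Both lifts of $e$ leave $z$, so $n_e(\gamma)=\pm2$ and $D_eV_\gamma\ne0$. This is again a contradiction.
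\end{proof}

\begin{proposition}\label{prop:rank}
The transcendence degree of $\F$ over $\Bbbk$ is at least $6g-5$.
\end{proposition}

\begin{proof}
We bound the dimension of the $\F$-vector space of $\Bbbk$-linear derivations of $\F$. Let $n$ be the number of zeros of $q$. Put $\varepsilon=1$ if $q$ is a square, and $\varepsilon=0$ otherwise.

By Lemma~\ref{lem:all-multipliers}, we may form $D'_e=H_e^{-1}D_e$. Equation \eqref{eq:derivation} becomes
\begin{equation}\label{eq:log-derivation}
D'_e\log V_\gamma=-2n_e(\gamma),\qquad
D'_e\log S_b=-2n_e(c_b)+\nu_a(b)+\nu_{a'}(b).
\end{equation}
Here $\nu_a(a)=1$, $\nu_a(a+1)=1/u_a$, $\nu_a(a-1)=-1/u_{a-1}$, and the other values of $\nu_a$ are zero. In particular, $\nu_a$ depends only on the prong, and not on the edge.

We first construct derivations that annihilate all the $u_b$. For $\xi\in H^1(\Sigma,Z\cup\{x_0^\pm\};\Q)^-$, let $\partial_\xi$ be the derivation of $\mathcal R$ that multiplies the symbol of each path $c$ by $\xi(c)$. It annihilates $u_b$ because $\xi$ is anti-invariant.

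For an even closed walk, the terms $\nu$ cancel in $\sum_j(-1)^jD'_{e_j}$. This derivation is therefore induced by $\partial_\xi$, where $\xi$ is $-2$ times the crossing number with $\sum_j(-1)^j\hat e_j$. By Lemma~\ref{lem:walks}(3) and Lefschetz duality, the restrictions of these classes span $H^1(\Sigma,Z;\Q)^-$. That space has dimension $2g-2+n+\varepsilon$.

There is one further class. By (B2), some $\Q$-linear map $\chi:\C\to\Q$ vanishes on the periods of $H_1(\Sigma,Z;\Z)$ but not on the integral from $Z$ to $x_0^+$. The class $\xi=\chi\circ[\lambda]$ is nonzero and has zero restriction. The derivation $\partial_\xi$ preserves $I$, since $I$ is homogeneous. All generators of $\mathcal R$ are nonzero in $\F$, so independent classes $\xi$ give independent derivations. We have thus found
\begin{equation}\label{eq:torus-rank}
2g-1+n+\varepsilon
\end{equation}
independent derivations annihilating every $u_b$.

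Next we compute the rank of the action on the $u_b$. The path defining $u_b$ crosses only the prong $b+1$. By \eqref{eq:log-derivation},
\[
D'_e\log u_b=\mu_a(b)+\mu_{a'}(b),
\]
where $\mu_a(b)$ depends only on $a$ and $b$. It vanishes unless $a\in\{b-1,b,b+1,b+2\}$. At a zero of order $m\ge2$, we have $\mu_{b+2}(b)=-1/u_{b+1}$. The matrix $\mu_a(b)$ with $4\le a\le m+2$ and $2\le b\le m$ is therefore triangular and invertible. Summing $m-1$ over all zeros, we see that the vectors $\mu_a$ span a space of dimension at least $4g-4-n$.

By Lemma~\ref{lem:walks}(1), the sums $\mu_a+\mu_{a'}$ over all edges span a subspace of codimension at most one in that space. They span all of it if there is an odd closed walk, as there is when $\varepsilon=0$. The rank is thus at least $4g-4-n-\varepsilon$. Adding \eqref{eq:torus-rank} gives $6g-5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
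Choose $6g-5$ generators of $\mathcal R$ that are algebraically independent in $\F$, and fix a realization on a sector. Suppose that a nonzero polynomial $P$ in these generators satisfies $P^v=0$. Write $P=\sum_\omega P_\omega$ as a sum of nonzero homogeneous parts. Choose a ray in the sector on which the numbers $\re(t\omega)$ are distinct. For the largest of them, Lemma~\ref{lem:realization}(2) shows that $P_\omega^v$ is exponentially smaller than $e^{t\omega}$. Hence $P_\omega\in I\subset\mathfrak p$, a contradiction. The realizations of the chosen generators are therefore algebraically independent over $\Bbbk$.

Regard $\rho_s$ as a representation over the field of meromorphic functions on the sector. It is absolutely irreducible. Over an algebraic closure, it is thus conjugate to a representation whose entries are algebraic over its trace field. By Lemma~\ref{lem:realization}(3), all realizations are algebraic over the field generated by $\Bbbk$, the traces, and one coordinate of $\ell_s$. The traces consequently have transcendence degree at least $6g-6$ over $\Bbbk$. The reverse inequality holds because $\dim\X(\Gamma)=6g-6$.
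\end{proof}

\section{Saddle connections on a general surface}\label{sec:flat}

We now let $X$ vary and assume $g\ge3$. Let $\mathcal S$ be a connected component of a stratum of holomorphic quadratic differentials. Squares are allowed, and for them we use the notation $\mathcal H(\cdot)$ of the corresponding strata of one-forms. Periods identify $\mathcal S$ locally with $H^1(\Sigma,Z;\C)^-$. We call a subvariety of $\mathcal S$ \emph{dominant} if its image in $\mathcal M_g$ is dense.

A limit of parallel saddle connections of bounded length is a chain of parallel saddle connections. Hence an isolated connection stays isolated on nearby surfaces in $\mathcal S$. Each condition of Definition~\ref{def:well-connected} therefore defines an open subset of $\mathcal S$, and this subset is $\GL_2^+(\R)$-invariant.

\subsection{Orbit closures}

We use two theorems, applied to the translation surfaces $(\Sigma,\lambda)$. By Eskin--Mirzakhani--Mohammadi \cite[Section~2]{EMM15}, every closed $\GL_2^+(\R)$-invariant set is a finite union of \emph{affine invariant submanifolds}, which are locally defined by real linear equations in period coordinates. By Filip \cite{Fil16}, each of these is algebraic, and its tangent spaces are mixed Hodge substructures. The latter means that they are compatible with the decomposition
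\begin{equation}\label{eq:hodge}
H^1(\Sigma,Z;\C)^-=W_0\oplus H^{1,0}\oplus H^{0,1}.
\end{equation}
Here $W_0$ is the kernel of the map to absolute cohomology. The other summands consist of the relative classes of anti-invariant holomorphic and antiholomorphic forms.

\begin{lemma}\label{lem:dominant}
A proper affine invariant submanifold $\mathcal N\subset\mathcal S$ is not dominant. If $\mathcal S$ is the stratum with simple zeros, then $\mathcal N$ contains no nonempty open subset of any $Q(X)$.
\end{lemma}

\begin{proof}
Let $q$ vary in $\mathcal S$ with $X$ fixed. The derivative $\dot q$ vanishes to order at least $m-1$ at a zero of order $m$. Therefore $\dot\lambda=\dot q/2\lambda$ is holomorphic on $\Sigma$. Since $\lambda$ vanishes on $Z$, the motion of the zeros does not contribute to the derivatives of the periods. Thus the tangent vectors to the fibers of $\mathcal S\to\mathcal M_g$ lie in $H^{1,0}$.

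If $\mathcal N$ is dominant, it submerses onto $\mathcal M_g$ at a general point. At such a point, $T\mathcal N+H^{1,0}=T\mathcal S$. Compatibility with \eqref{eq:hodge} gives $T\mathcal N\supset W_0\oplus H^{0,1}$. As $T\mathcal N$ is real, it equals $T\mathcal S$, a contradiction.

For simple zeros, $W_0=0$ and the tangent space of $Q(X)$ is all of $H^{1,0}$. No proper real subspace contains it.
\end{proof}

\subsection{Construction of isolated connections}

Call a differential \emph{generic} if its saddle connections are parallel only when their classes are proportional. Generic differentials are dense in $\mathcal S$.

\begin{lemma}\label{lem:spanning}
Every dominant component $\mathcal S$ contains a differential satisfying Definition~\ref{def:well-connected}\textup{(1)}.
\end{lemma}

\begin{proof}
Every component contains a surface made of one horizontal cylinder \cite{KZ03,Lan08}. Let $T$, $B$ and $C$ be the sets of horizontal connections that occur twice on its top, twice on its bottom, and once on each. The sets $T$ and $B$ are both empty or both nonempty. Together with one connection crossing the cylinder, these connections span $H_1(\Sigma,Z;\Q)^-$. The only relation among them is $\sum T=\sum B$. Choose their lengths with no other rational relation.

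We first find an isolated connection crossing the cylinder once. A choice of one vertex on the top and one on the bottom turns the two boundaries into words. A crossing between these vertices is isolated if no proper initial segments of the two words have the same length. If $C\ne\emptyset$, arrange that the top word begins, and the bottom word ends, with the same element of $C$.

If $C=\emptyset$, two proper initial segments have equal length only if each contains every letter of its word exactly once. Should this occur for all choices of vertices, both words are squares. The half-turn of the cylinder is then an automorphism fixing all period coordinates, so it persists on an open subset of $\mathcal S$. This is impossible, since a general curve of genus at least three has no nontrivial automorphism.

An isolated crossing therefore exists. Its image under the Dehn twist of the cylinder is also isolated. The difference of the two classes is the class of the core, which is $\sum C+2\sum T$.

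Now let $e$ belong to $C$, or to $T$ with $|T|\ge2$, or to $B$ with $|B|\ge2$. A nonnegative combination of horizontal classes that is proportional to the class of $e$ can involve only $e$. It follows that $e$ is isolated on all sufficiently close generic surfaces. Otherwise, parallel connections of length at most $|e|$ would converge to a horizontal chain of proportional class and of length at most $|e|$. Such a chain is $e$ itself.

On a nearby generic surface, the isolated connections thus span these classes, a crossing, and the core. If $T$ or $B$ has one element, its class is recovered from the core and the classes in $C$.
\end{proof}

\begin{lemma}\label{lem:triangle}
In every dominant component $\mathcal S$, each of the conditions \textup{(2)} and \textup{(3)} of Definition~\ref{def:well-connected} holds for some differential.
\end{lemma}

\begin{proof}
The component is invariant under scaling, so dominance gives $\dim\mathcal S\ge3g-2$. The number $n$ of zeros is thus at least $g$ for nonsquares, and at least $g-1$ for squares. Moreover, $\mathcal S$ is not hyperelliptic.

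Suppose first that $n\ge3$. By the classification of components \cite{KZ03,Lan08,CM14}, a nonhyperelliptic component of holomorphic differentials in genus at least three is obtained by breaking up the zero of a differential with a single zero. For squares, one breaks up the zero of the one-form. All small configurations of the new zeros occur; see \cite[Proposition~4.7]{HM79} and \cite{KZ03}. They all lie in the same component, because configuration spaces of points in a disk are connected.

For such a surface, the zeros lie in a small convex disk, which is $\mathrm{CAT}(0)$ for the flat metric. The saddle connections in this disk join all the zeros together, and they are shorter than all other saddle connections. Two of them meet in at most one point, so their union is a forest. The complement of its preimage is connected in each component of $\Sigma$. Indeed, in the nonsquare case the cover remains nontrivial outside the disk. No nonzero combination of the two classes is therefore a boundary. After a generic perturbation, all connections in the disk are isolated, which gives (2).

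For (3), put three zeros much closer to one another than to the rest. For each of the three, consider the configurations in which it lies on the geodesic between the other two. These three sets are closed and disjoint. None is the whole configuration space, since the other two zeros can be brought very close together. By connectedness, they do not cover it. On their open complement, the three zeros are the vertices of a flat triangle. A generic perturbation makes its sides isolated.

If $n=2$, then $g=3$ and $\mathcal S$ corresponds to $\mathcal H(3,1)$ or $\mathcal H^{\mathrm{odd}}(2,2)$. For squares, condition (1) implies that the isolated connections join all zeros, so Lemma~\ref{lem:spanning} gives (2). For (3), take a cylinder with top word $123456$, and with bottom word $154263$ or $153624$, respectively.

The zeros of the one-form correspond to the cycles of the permutation $j\mapsto b(j)-1\pmod6$, where $b(j)$ follows $j$ cyclically on the bottom. A cycle of length $k+1$ gives a zero of order $k$. The cycle types are $(4,2)$ and $(3,3)$, as required. The second surface is not in the hyperelliptic component, because its cyclic bottom word is not the reverse of its top word.

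Let $x$ be the bottom vertex between $1$ and $5$. Consider the crossings from $x$ to the two ends of the top side $6$. For one, the top word begins and the bottom word ends with $1$. For the other, the bottom word begins and the top word ends with $5$. By the proof of Lemma~\ref{lem:spanning}, these two crossings and the side $6$ are isolated on nearby generic surfaces. They bound a triangle.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:flat} and~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
There are finitely many components of strata in genus $g$. In a dominant component, the set where any one condition of Definition~\ref{def:well-connected} fails is closed and invariant. It is proper by Lemmas~\ref{lem:spanning} and~\ref{lem:triangle}. It is therefore a finite union of proper affine invariant submanifolds. These are algebraic, and none is dominant by Lemma~\ref{lem:dominant}.

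Remove from $\mathcal M_g$ the Zariski closures of their images, and of the images of the nondominant components. The remaining set is $\mathcal U_g$. For the first assertion, note that the stratum with simple zeros is dominant, and apply the second part of Lemma~\ref{lem:dominant}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X\in\mathcal U_g$, and let $C\subset W$ be an irreducible algebraic curve through a primitive point. The imprimitive points form a closed analytic subset of $\MdR(X)$, so the arc given by Lemma~\ref{lem:arc} contains primitive connections. Its leading differential is well connected by Theorem~\ref{thm:flat}. By Theorem~\ref{thm:criterion}, the traces have transcendence degree $6g-6$ over $\C(C)\subset\Bbbk$. Since $\X(\Gamma)$ is irreducible of that dimension, the graph of $\RH|_C$ is Zariski dense in $C\times\X(\Gamma)$.

Primitive points are dense in $W$, and each lies on such a curve. The Zariski closure of the graph of $\RH|_W$ is therefore $W\times\X(\Gamma)$.
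\end{proof}

\begin{thebibliography}{GKM00}

\bibitem[CT26]{CT26} S.~Cao and S.~Tan, \emph{Boundary fibers of the holonomy map for complex projective structures}, arXiv:2611.01928.

\bibitem[CM14]{CM14} D.~Chen and M.~M\"oller, \emph{Quadratic differentials in low genus: exceptional and non-varying strata}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014), 309--369.

\bibitem[CS83]{CS83} M.~Culler and P.~B. Shalen, \emph{Varieties of group representations and splittings of $3$-manifolds}, Ann. of Math. \textbf{117} (1983), 109--146.

\bibitem[DDP93]{DDP93} E.~Delabaere, H.~Dillinger, and F.~Pham, \emph{R\'esurgence de Voros et p\'eriodes des courbes hyperelliptiques}, Ann. Inst. Fourier \textbf{43} (1993), 163--199.

\bibitem[Dum15]{Dum15} D.~Dumas, \emph{Skinning maps are finite-to-one}, Acta Math. \textbf{215} (2015), 55--126.

\bibitem[Dum17]{Dum17} D.~Dumas, \emph{Holonomy limits of complex projective structures}, Adv. Math. \textbf{315} (2017), 427--473.

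\bibitem[DK09]{DK09} D.~Dumas and A.~E. Kent, \emph{Bers slices are Zariski dense}, J. Topol. \textbf{2} (2009), 373--379.

\bibitem[Eca81]{Eca81} J.~\'Ecalle, \emph{Les fonctions r\'esurgentes}, Publ. Math. Orsay, 1981.

\bibitem[EMM15]{EMM15} A.~Eskin, M.~Mirzakhani, and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space}, Ann. of Math. \textbf{182} (2015), 673--721.

\bibitem[Fil16]{Fil16} S.~Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. \textbf{183} (2016), 681--713.

\bibitem[GMN13]{GMN13} D.~Gaiotto, G.~W. Moore, and A.~Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. \textbf{234} (2013), 239--403.

\bibitem[GKM00]{GKM00} D.~Gallo, M.~Kapovich, and A.~Marden, \emph{The monodromy groups of Schwarzian equations on closed Riemann surfaces}, Ann. of Math. \textbf{151} (2000), 625--704.

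\bibitem[HM79]{HM79} J.~Hubbard and H.~Masur, \emph{Quadratic differentials and foliations}, Acta Math. \textbf{142} (1979), 221--274.

\bibitem[IN14]{IN14} K.~Iwaki and T.~Nakanishi, \emph{Exact WKB analysis and cluster algebras}, J. Phys. A \textbf{47} (2014), 474009.

\bibitem[KZ03]{KZ03} M.~Kontsevich and A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. \textbf{153} (2003), 631--678.

\bibitem[Lan08]{Lan08} E.~Lanneau, \emph{Connected components of the strata of the moduli spaces of quadratic differentials}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008), 1--56.

\bibitem[Lev96]{Lev96} B.~Ya. Levin, \emph{Lectures on entire functions}, Transl. Math. Monogr. 150, Amer. Math. Soc., 1996.

\bibitem[MR92]{MR92} B.~Malgrange and J.-P. Ramis, \emph{Fonctions multisommables}, Ann. Inst. Fourier \textbf{42} (1992), 353--368.

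\bibitem[Osw22]{Osw22} A.~Oswal, \emph{Bi-algebraicity in the rank one Riemann--Hilbert correspondence via o-minimality}, arXiv:2204.06757.

\bibitem[PT26]{PT26} J.~Pila and J.~Tsimerman, \emph{Ax--Schanuel and the rank one Riemann--Hilbert correspondence}, arXiv:2610.09714.

\bibitem[vdPS03]{vdPS03} M.~van der Put and M.~F. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem[Sei67]{Sei67} A.~Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967), 22--42.

\bibitem[Sib75]{Sib75} Y.~Sibuya, \emph{Global theory of a second order linear ordinary differential equation with a polynomial coefficient}, North-Holland, 1975.

\bibitem[Sim91]{Sim91} C.~Simpson, \emph{Asymptotic behavior of monodromy}, Lecture Notes in Math. 1502, Springer, 1991.

\bibitem[Sim93]{Sim93} C.~Simpson, \emph{Subspaces of moduli spaces of rank one local systems}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{26} (1993), 361--401.

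\bibitem[Sim94]{Sim94} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{80} (1994), 5--79.

\bibitem[Sim97]{Sim97} C.~Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Algebraic geometry (Santa Cruz, 1995), Proc. Sympos. Pure Math. 62, Part 2, Amer. Math. Soc., 1997, 217--281.

\bibitem[Vor83]{Vor83} A.~Voros, \emph{The return of the quartic oscillator: the complex WKB method}, Ann. Inst. H. Poincar\'e Sect. A \textbf{39} (1983), 211--338.

\bibitem[Wri20]{Wri20} A.~Wright, \emph{Totally geodesic submanifolds of Teichm\"uller space}, J. Differential Geom. \textbf{115} (2020), 565--575.

\end{thebibliography}

\end{document}
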